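\documentclass[oneside,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{claim}{Claim}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}
\newcommand{\U}{\mathcal U}
\newcommand{\A}{\mathcal A}
\newcommand{\R}{\mathbb R}

\begin{document}
\title[Centralizers of partially hyperbolic systems]{Trivial centralizers for $C^r$-generic partially hyperbolic diffeomorphisms}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We solve Smale's centralizer problem for partially hyperbolic diffeomorphisms in every $C^r$ topology, $2\le r\le\infty$: a generic one commutes with no $C^1$ diffeomorphism other than its own powers. In the volume preserving case it commutes with no other bi-Lipschitz homeomorphism.
\end{abstract}
\maketitle

\section{Introduction}

Every diffeomorphism $f$ of a closed manifold commutes with its powers $f^n$, $n\in\mathbb Z$. The centralizer of $f$ is called trivial if it contains nothing else.

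Periodic points give a natural obstruction to further symmetries. If $g\circ f=f\circ g$ and $f^p(x)=x$, then $Dg(x)$ conjugates $Df^p(x)$ to $Df^p(g(x))$. Generically distinct periodic orbits have distinct eigenvalues, so $g$ preserves each of them. This says little about $g$ when periodic points are scarce.

Does a $C^r$-generic diffeomorphism have trivial centralizer?

This question comes from the twelfth problem on Smale's list~\cite{Sm}. Bonatti, Crovisier and Wilkinson~\cite{BCW} answered it positively for $r=1$. For $r\ge2$ there are positive answers on the circle~\cite{Ko} and under uniform hyperbolicity assumptions~\cite{PY1,PY2,Fi,RV}. Burslem~\cite{Bu} studied the partially hyperbolic case and obtained generic triviality in the $C^\infty$ topology near certain model examples. More recent work describes centralizers in dimension three~\cite{BG} and near algebraic systems~\cite{DWX,W,WW}. When the center is one dimensional, periodic points are supplied by the closing lemma of Gan and Shi~\cite{GS}. To our knowledge the question has remained open for general partially hyperbolic diffeomorphisms for every $r\ge2$.

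We answer it for all diffeomorphisms that have a dominated, uniformly expanding subbundle. The proof uses no periodic points.

The idea comes from the work of Gogolev and Guysinsky~\cite{GG} on smooth conjugacy. They show that a conjugacy which is Lipschitz along an expanding foliation intertwines the canonical densities on the leaves exactly. To see this they use the dynamics to magnify a neighborhood of one point of differentiability. We apply their identity to conjugacies of $f$ with itself, and let it take over the role of periodic data.

\section{Formulation of the main result}

Let $M$ be a closed connected manifold of dimension $d\ge2$. We call a diffeomorphism $f$ \emph{partially hyperbolic} if there are a continuous invariant splitting $TM=E\oplus E^u$ into nonzero subbundles and a Riemannian metric such that
$$
\|Df(v)\|>\max\{1,\|Df(v')\|\}
$$
for all $x\in M$ and all unit vectors $v\in E^u(x)$, $v'\in E(x)$. This is a $C^1$-open condition. It holds for Anosov diffeomorphisms and for diffeomorphisms with the usual splitting $E^s\oplus E^c\oplus E^u$; see~\cite{Go} for adapted metrics.

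\begin{theorem}
Let $2\le r\le\infty$. The space of partially hyperbolic $C^r$ diffeomorphisms of $M$ has a residual subset $\mathcal R$ such that every $C^1$ diffeomorphism commuting with $f\in\mathcal R$ is a power of $f$.
\end{theorem}

\begin{remark}
We assume nothing about the dimension of the center, bunching, dynamical coherence, accessibility or recurrence.
\end{remark}

\begin{remark}
Passing to inverses covers the case of a contracting subbundle. On a three dimensional manifold every $C^1$-robustly transitive diffeomorphism has a splitting of one of these two types~\cite{DPU}. So Smale's question has a positive answer among robustly transitive diffeomorphisms in dimension three.
\end{remark}

An invariant volume lets us weaken the regularity of the commuting map.

\begin{theorem}
Consider the space of partially hyperbolic $C^r$ diffeomorphisms that preserve a given smooth volume, $2\le r\le\infty$, or the space of partially hyperbolic $C^\infty$ diffeomorphisms that preserve a given symplectic form. This space has a residual subset $\mathcal R$ such that every bi-Lipschitz homeomorphism commuting with $f\in\mathcal R$ is a power of $f$.
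\end{theorem}

\begin{remark}
Lipschitz cannot be replaced by H\"older. By structural stability, every perturbation of a hyperbolic toral automorphism commutes with a H\"older involution conjugate to $-\mathrm{Id}$.
\end{remark}

\section{Scheme of the proof}

We prove both theorems together, working in whichever space of diffeomorphisms is under consideration. Residuality is a local property. We therefore fix a $C^2$-small open set $\U$ in this space, the dimension $k=\dim E^u$, a metric, and constants $1<\lambda<\Lambda$. They are chosen so that every $f\in\U$ is $\Lambda$-Lipschitz and expands $E^u$ at least by the factor $\lambda$.

Let $W^u_f$ be the foliation tangent to $E^u$. We write $d^u$ for the distance in its leaves and $W^u_f(x,\ell)$ for the ball of radius $\ell$ in the leaf of $x$. Put $J_f=|\det Df|_{E^u}|$ and
$$
\rho_f(x,z)=\prod_{n\ge1}\frac{J_f(f^{-n}x)}{J_f(f^{-n}z)},\qquad z\in W^u_f(x).
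$$
These are the densities of Pesin and Sinai~\cite{PS}; their reciprocals are the functions used in~\cite{GG}. Let $\mu_{f,x}$ be the measure on $W^u_f(x)$ with density $\rho_f(x,\cdot)$ with respect to leaf volume. Moving $x$ in its leaf multiplies this measure by a constant, and
\begin{equation}\label{push}
f_*\mu_{f,x}=J_f(x)^{-1}\mu_{f,f(x)}.
\end{equation}

For $L\in\mathbb N$ let $\mathcal H_L$ be the compact space of $L$-bi-Lipschitz homeomorphisms of $M$, with the uniform distance. Let $\A_L(f)$ be the set of those $g\in\mathcal H_L$ which commute with $f$, map each leaf of $W^u_f$ onto a leaf, and satisfy
\begin{equation}\label{affine}
g_*\mu_{f,x}\ \text{ is a constant multiple of }\ \mu_{f,g(x)}\quad\text{for every }x\in M.
\end{equation}
The first two lemmas show that these sets contain all the maps we care about.

\begin{lemma}
Every $C^1$ diffeomorphism commuting with $f\in\U$ belongs to $\A_L(f)$ for some $L$.
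\end{lemma}

\begin{lemma}
If $f\in\U$ preserves volume, then every bi-Lipschitz homeomorphism commuting with $f$ belongs to $\A_L(f)$ for some $L$.
\end{lemma}

Unlike differentiability, property~(\ref{affine}) survives uniform limits.

\begin{lemma}
The set $\{(f,g):g\in\A_L(f)\}$ is closed in $\U\times\mathcal H_L$.
\end{lemma}

Next we locate a point at which a nontrivial symmetry can be destroyed, and then destroy it.

\begin{lemma}
Suppose that $g\in\A_L(f)$ is not a power of $f$. Then for every $m$ there is a point $x$ such that $g(x)\ne f^j(x)$ for $|j|\le m$ and $f^j(x)\ne x$ for $1\le j\le m$.
\end{lemma}

\begin{lemma}
Suppose that $g\in\A_L(f)$ is not a power of $f$. Then there are $\varepsilon>0$ and diffeomorphisms $f'\in\U$, arbitrarily $C^r$-close to $f$, such that no element of $\A_L(f')$ is $\varepsilon$-close to $g$.
\end{lemma}

The theorems follow. By Lemma 3 the map $f\mapsto\A_L(f)$ is upper semicontinuous, with nonempty compact values in $\mathcal H_L$. Such a map is continuous on a residual set~\cite{Fo}. By Lemma 5, at a point of continuity $\A_L(f)$ consists of powers of $f$. It remains to intersect these residual sets over $L$ and to apply Lemmas 1 and 2.

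The main work is Lemma 5. We place $D$ small perturbations along one unstable plaque and switch each of them on or off. Suppose that every resulting diffeomorphism has a symmetry close to $g$. We show that~(\ref{affine}) allows one to recover the position of all the switches from far fewer than $D$ bits of information. This is impossible.

\begin{remark}
Passing to the Lipschitz closure of the centralizer, and comparing Jacobians along the orbits of $x$ and $g(x)$, are ideas from~\cite{BCW}. There the discrepancy is made large by $C^1$-small perturbations. Here an arbitrarily small discrepancy is enough, because~(\ref{affine}) is exact. Discretizing unknown orbits in order to count bad parameters is in the spirit of~\cite{KH}. The construction in Section 4.4 is related to that of invariant sets avoiding a small ball~\cite{Pr}.
\end{remark}

Section 4.1 collects facts about unstable plaques. Lemmas 1--4 are proved in Section 4.2, and Lemma 5 in Sections 4.3--4.5.

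\section{Proof of Theorems 1 and 2}

\subsection{Strong unstable plaques}

We use the following standard properties; see~\cite{BP,HPS,PSW}. They hold uniformly on $\U$, with a small constant $\ell_0\in(0,1)$.

\begin{itemize}
\item[(U1)] The leaves of $W^u_f$ are $C^r$. Plaques of bounded size have bounded curvature and depend continuously on $(f,x)$ in the $C^1$ topology. The function $\rho_f(x,z)$ is continuous in $(f,x,z)$ and Lipschitz along plaques. The foliation is absolutely continuous. A Lipschitz curve which is almost everywhere tangent to $E^u$ lies in a leaf.

\item[(U2)] Let $d^u(z,z')\le\ell_0/\Lambda$, and let $d(f^jz,f^jz')\le\beta\le\ell_0/(2\Lambda)$ for $1\le j\le n$. Then $d^u(f^jz,f^jz')\le2\beta\lambda^{j-n}$ for $0\le j\le n$.

\item[(U3)] Let $f,f'\in\U$, $\ell\le\ell_0$ and $d(z,z')\le e^{-N}$. Suppose that $f=f'$ on the balls $B(f^{-n}z,\ell\lambda^{-n})$, $1\le n\le N$. Write $W^u_f(z,\ell/2)$ and $W^u_{f'}(z',\ell/2)$ as graphs in a fixed chart. Then, on the common domain, the two graphs differ by at most $Ce^{-cN}$, and so do the densities of $\mu_{f,z}$ and $\mu_{f',z'}$. Here $C,c>0$ do not depend on $N$.
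\end{itemize}

Property (U2) follows by induction from the fact that $d^u\le2d$ at leaf distances up to $\ell_0$.

For (U3), first let $z=z'$. The maps $f^{-n}$ and $(f')^{-n}$, $n\le N$, coincide on $W^u_{f'}(z,\ell)$. So this plaque is the image under $f^N$ of a disc through $f^{-N}z$ tangent to the unstable cone. The graph transform is a contraction, hence the plaque is exponentially $C^1$-close to $W^u_f(z)$. Now compare the products that define the two densities, and fix a small $c'>0$. Corresponding factors with $n\le c'N$ are exponentially close to each other, and the remaining tails are exponentially close to $1$. Finally, one passes from $z$ to $z'$ using the H\"older dependence of the plaques and densities of $f'$ on the base point.

\subsection{Commuting maps and the affine structure}

In this section we drop $f$ from the notation when it is fixed.

\begin{proof}[Proof of Lemma 1]
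A dominated splitting with prescribed dimensions is unique. So $Dg$ preserves $E^u$, and $g$ permutes the leaves. The continuous positive function $h=|\det Dg|_{E^u}|$ satisfies $h(fz)J(z)=J(gz)h(z)$. Hence for $z\in W^u(x)$ the products telescope:
$$
\rho(gx,gz)=\rho(x,z)\,\frac{h(x)}{h(z)}\,\lim_{n\to\infty}\frac{h(f^{-n}z)}{h(f^{-n}x)}=\rho(x,z)\,\frac{h(x)}{h(z)}.
$$
By the change of variables formula this is~(\ref{affine}).
\end{proof}

\begin{proof}[Proof of Lemma 3]
Let $(f_n,g_n)\to(f,g)$ with $g_n\in\A_L(f_n)$. Then $g$ commutes with $f$. By (U1), both $g$ and $g^{-1}$ map plaques into leaves. The proportionality constants in~(\ref{affine}) for $g_n$ are bounded away from $0$ and $\infty$, because $g_n$ is $L$-bi-Lipschitz along leaves. Pass to a subsequence along which they converge, and integrate continuous functions supported in a plaque. This gives~(\ref{affine}) for $g$ on each plaque. The constants agree on overlapping plaques, so~(\ref{affine}) holds on whole leaves.
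\end{proof}

\begin{proof}[Proof of Lemma 2]
The map $g$ is differentiable almost everywhere. If it is differentiable at $z$, then it is differentiable along the whole orbit of $z$, with $Dg$ and $(Dg)^{-1}$ bounded. Uniqueness of dominated splittings holds along each orbit, so $Dg\,E^u(z)=E^u(gz)$. By absolute continuity this holds almost everywhere on almost every plaque. By Fubini's theorem and (U1), such a plaque is mapped into a leaf. By continuity every plaque is. The same applies to $g^{-1}$.

Thus on each leaf $g^{-1}_*\mu_{g(x)}=h\,\mu_x$, where $h$ is locally bounded away from $0$ and $\infty$. We now adapt the magnification argument of~\cite[Section 4.3]{GG}. Put
$$
B_n(z)=f^{-n}W^u(f^nz,\ell_0).
$$
If $n'\ge n$ and $B_{n'}(z')$ meets $B_n(z)$, then $B_{n'}(z')\subset f^{-n}W^u(f^nz,3\ell_0)$. By~(\ref{push}), the $\mu_x$-measure of the last set is at most a constant times that of $B_n(z)$. So the Vitali covering argument applies to these sets, and with it the Lebesgue differentiation theorem. For almost every $z$ in every leaf, the mean of $|h-h(z)|$ over $B_n(z)$ tends to zero.

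By absolute continuity and Poincar\'e recurrence, almost every $z\in M$ has this property and is recurrent. Apply $f^n$ and use~(\ref{push}). On $W^u(f^nz,\ell_0)$, the measure $g^{-1}_*\mu_{g(f^nz)}$ differs in total variation by $o(1)$ from a multiple of $\mu_{f^nz}$. The multiple is bounded away from $0$ and $\infty$. Let $f^nz$ tend to $z$ along a subsequence. We obtain exact proportionality on $W^u(z,\ell_0)$. Such points $z$ are dense, so the limiting argument from the proof of Lemma 3 gives~(\ref{affine}) everywhere.
\end{proof}

\begin{proof}[Proof of Lemma 4]
A leaf contains at most one periodic point, because a common power fixing two of them would expand the distance between them. In particular the closed set of points of period at most $m$ is nowhere dense. So if the lemma fails, the closed sets $F_j=\{g=f^j\}$, $|j|\le m$, cover $M$.

Two different sets $F_j$ meet only at periodic points. Remove from a leaf its periodic point, if it has one. Each component of what remains lies in a single $F_j$.

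There can be two components only if $k=1$. Suppose they lie in $F_i$ and $F_j$, and let $z$ be the removed point. Then $f^iz=f^jz$. By~(\ref{affine}) and~(\ref{push}), the unstable Jacobians of $f^i$ and $f^j$ at $z$ are equal. Since $J>1$, this forces $i=j$.

Hence each leaf lies in exactly one $F_j$. The sets $\{x:W^u(x)\subset F_j\}$ are closed and disjoint, and they cover $M$. Since $M$ is connected, $g$ is a power of $f$.
\end{proof}

\subsection{A family of perturbations and a counting argument}

We begin the proof of Lemma 5. Fix $f$, $g$ and $L$, and choose $m$ with
\begin{equation}\label{m}
\frac{L\lambda^{-m}}{\lambda-1}<10^{-4},\qquad 3^{1/m}<\sqrt\lambda.
\end{equation}
Take $x$ from Lemma 4, and put $y=g(x)$, $\bar x=g^{-1}(x)$.

At each of these three points choose a smooth chart $(u,w)\in\R^k\times\R^{d-k}$ centered at the point. We require its differential at the center to be an isometry taking $E^u$ to $\R^k\times\{0\}$. In the volume preserving case we also require the volume to be a constant multiple of Lebesgue measure in the chart at $x$; this is possible by Moser's theorem. We call $u$ the horizontal coordinate, and write $B^k(s)=\{|u|<s\}$.

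Let $U,\hat U,\bar U$ be the balls of radius $100L\delta$ about $x,y,\bar x$. Choose $\delta>0$ so small that $100L\delta<\ell_0/\Lambda$, the balls are disjoint, and the following hold for all $f'$ close to $f$.
\begin{itemize}
\item[(C1)] In these balls the charts distort distances by a factor less than $1.01$, and the plaques of $W^u_{f'}$ are graphs of slope less than $0.01$ over the horizontal coordinate.
\item[(C2)] For $1\le j\le m$ the set $(f')^j(U\cup\bar U)$ is disjoint from $U\cup\bar U$, and $(f')^{-j}(\hat U)$ is disjoint from $U$.
\end{itemize}
Condition (C2) can be achieved by the choice of $x$. Put $\varepsilon=\delta/(100L)$.

From now on only a large integer $D$ varies. Put
$$
\sigma=D^{-2},\qquad \tau=\exp(-D^{1/4}),\qquad N=\lfloor D^{1/2}\rfloor.
$$
The letters $C,c$ denote positive constants independent of $D$ and of the parameter $t$ introduced below.

\smallskip
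\noindent{\bfseries The perturbations.}
Let $P=\{(u,\gamma(u)):u\in B^k(4\delta)\}$ be the plaque of $W^u_f$ through $x$. For $1\le i\le D$ put $u_i=(i\delta/D)e_1$ and $z_i=(u_i,\gamma(u_i))$. The closed balls $S_i$ of radius $2\sigma$ about the points $z_i$ are disjoint. Call them \emph{sites}, and let $S$ be their union.

We construct a diffeomorphism $\varphi_i$ which is supported in $S_i$, preserves $P$, and acts on $P$, in the horizontal coordinate, by
\begin{equation}\label{dilate}
u\mapsto u_i+e^\tau(u-u_i)\qquad\text{for }|u-u_i|\le\sigma/3.
\end{equation}
Fix a smooth divergence free vector field $X$ on $\R^d$, supported in the unit ball and equal to $(u,-\frac{k}{d-k}w)$ on the ball of radius $1/2$. It is obtained by cutting off a primitive of the corresponding closed $(d-1)$-form. After averaging under $w\mapsto-w$, it is tangent to $\{w=0\}$. Let $\varphi_i$ be the time-$\tau$ map of $\sigma X((\,\cdot-(u_i,0))/\sigma)$, conjugated by
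$$
\Gamma(u,w)=(u,w+\gamma(u)).
$$
The map $\Gamma$ is $C^r$ and preserves Lebesgue measure. So $\varphi_i$ is $C^r$, and it preserves volume in the volume preserving case.

In the symplectic case we use a Hamiltonian flow instead. The plaque $P$ is smooth, and it is isotropic because $f^{-1}$ contracts $E^u$. Let $Y$ be the vector field $u-u_i$ on $P$, cut off outside $\{|u-u_i|\le\sigma/2\}$ at scale $\sigma$. In the coordinates straightened by $\Gamma$, the form $\omega(Y,\cdot)$ along $P$ equals $\sum_l h_l(u)\,dw_l$. Cut off the function $\sum_l h_l(u)w_l$ in the variable $w$ at scale $\sigma$. Its Hamiltonian vector field equals $Y$ on $P$, and we take its time-$\tau$ map.

For $t\in\{0,1\}^D$ put
$$
\varphi_t=\prod_i\varphi_i^{t_i},\qquad f_t=f\circ\varphi_t.
$$
Let $\Phi_t$ be the map induced by $\varphi_t|_P$ in the horizontal coordinate. We have $\tau\sigma^{-j}\to0$ for every $j$. So $\Gamma^{-1}\varphi_t\Gamma\to\mathrm{Id}$ in $C^\infty$ as $D\to\infty$, uniformly in $t$. Composition is continuous in the $C^r$ topology, hence $f_t\to f$ in $C^r$, uniformly in $t$. The $C^0$ distance from $f_t$ to $f$ is at most $C\tau$.

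Suppose that Lemma 5 fails for our $\varepsilon$. Then for all large $D$ and all $t$ we can choose $g_t\in\A_L(f_t)$ which is $\varepsilon$-close to $g$. Put $y_t=g_t(x)$. Note that $g_t^{-1}$ is $L\varepsilon$-close to $g^{-1}$.

Write the plaque $P_t$ of $f_t$ through $x$ as the graph of $\gamma_t$ over $B^k(4\delta)$. Write the plaque of $f_t$ through $y_t$, in the chart at $y$, as the graph of $\hat\gamma_t$ over $B^k(5L\delta)$. Let $\eta$, $\eta_t$ and $\hat\eta_t$ be the densities of $\mu_{f,x}$, $\mu_{f_t,x}$ and $\mu_{f_t,y_t}$ in the horizontal coordinates.

The map $g_t|_{P_t}$ induces a $1.1L$-bi-Lipschitz embedding $G_t\colon B^k(4\delta)\to B^k(5L\delta)$. By~(\ref{affine}),
\begin{equation}\label{transport}
(G_t)_*(\eta_t\,du)=\kappa_t\,\hat\eta_t\,du\quad\text{on the image of }G_t,\qquad C^{-1}\le\kappa_t\le C.
\end{equation}

\begin{claim}
For large $D$ there are $t\ne t'$ such that each of
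$$
|\gamma_t-\gamma|,\quad|\gamma_{t'}-\gamma|,\quad|\eta_t-\eta|,\quad|\eta_{t'}-\eta|,\quad
|\hat\gamma_t-\hat\gamma_{t'}|,\quad|\hat\eta_t-\hat\eta_{t'}|,\quad|\kappa_t-\kappa_{t'}|
$$
is everywhere at most $Ce^{-cN}$.
\end{claim}

\begin{proof}
Put $\ell=20L\delta$. The sites are evenly spaced in a row, so a ball of radius $s$ meets at most $2+3sD/\delta$ of them.

Consider the balls $B(f^{-n}x,\ell\lambda^{-n})$, $1\le n\le N$. By (C2), those with $n\le m$ meet no site. By~(\ref{m}), the number of sites met by the others is at most
$$
\sum_{n=m+1}^N(2+60LD\lambda^{-n})\le 2N+0.006D\le D/20.
$$
We only use parameters $t$ which vanish at these sites. There are at least $2^{19D/20}$ such parameters. For each of them (U3) gives the required bounds on $\gamma_t-\gamma$ and $\eta_t-\eta$.

Let $I_t$ be the set of indices of the sites met by the balls $B(f_t^{-n}y_t,\ell\lambda^{-n})$, $1\le n\le N$. The same count gives $|I_t|\le D/20$. Partition $\hat U$ into at most $Ce^{dN}$ sets of diameter at most $e^{-N}$. Partition the range of $\kappa_t$ into intervals of length at most $e^{-N}$. Assign to $t$ the following data:
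\begin{itemize}
\item the set containing $y_t$ and the interval containing $\kappa_t$;
\item the set $I_t$ and the restriction of $t$ to $I_t$.
\end{itemize}
For large $D$ the number of possible data is at most
$$
Ce^{(d+1)N}\sum_{j\le D/20}\binom Dj2^j<2^{D/2}.
$$
So two distinct parameters $t,t'$ have the same data. Then $f_t=f_{t'}$ on all the balls $B(f_t^{-n}y_t,\ell\lambda^{-n})$, $1\le n\le N$, and (U3) gives the remaining bounds.
\end{proof}

Fix such a pair $t,t'$. Exchanging them if necessary, fix an index $i$ with $t_i=0$ and $t'_i=1$. With $c$ as in Claim 1, put
$$
T=\Big\lfloor\frac{cN}{2\log\Lambda}\Big\rfloor,\qquad\text{so that}\qquad\Lambda^Te^{-cN}\le e^{-cN/2}.
$$

\subsection{A test function that ignores returns}

We want to detect the difference between $t_i$ and $t'_i$ by integrating a bump function in~(\ref{transport}). The difficulty is that orbits come back to the sites. The errors caused by these returns could be much larger than $\tau$. So we make the bump function constant on the pieces of $P$ that return.

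Put $R=4L\sigma$ and
$$
Z=\{z_1,\dots,z_D\}\cup g_t^{-1}\{z_1,\dots,z_D\}.
$$
The set $Z$ lies in $B(x,2\delta)\cup B(\bar x,3L\delta)$. Its points are at mutual distances at least $c/D$, which is much larger than $R$. Moreover,
\begin{equation}\label{margin}
d(z,Z)>R\quad\Longrightarrow\quad d(z,S)>2\sigma\ \text{ and }\ d(g_tz,S)>2\sigma.
\end{equation}

\begin{claim}
There is a continuous function $\psi\colon B^k(4\delta)\to[0,1]$, equal to $1$ for $|u-u_i|\le\sigma/20$ and to $0$ for $|u-u_i|\ge\sigma/4$, with the following property. Let $b,b'\in P$ have horizontal coordinates $u,u'\in B^k(3\delta)$. Let $1\le n\le T$ satisfy $d^u(f^nb,f^nb')\le\sigma$. Suppose that either $d(f^nb,Z)\le R$ or $n=T$. Then
$$
|\psi(u)-\psi(u')|\le C\lambda^{-T/2}.
$$
\end{claim}

\begin{proof}
Let $\zeta\in Z$ have coordinates $(\zeta^u,\zeta^w)$ in the chart at $x$ or at $\bar x$. A \emph{patch} is a piece of a leaf of $W^u_f$ which is a graph over $\{|u-\zeta^u|\le10R\}$, and whose value at $\zeta^u$ is within $10R$ of $\zeta^w$. Distinct patches are disjoint. In each leaf they form a locally finite family.

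Define $\pi\colon M\to M$ to be the identity outside the patches. On a patch let $\pi$ act radially in the horizontal coordinate, changing the distance $s$ from $\zeta^u$ to $\max\{0,2(s-5R)\}$. Then $\pi$ preserves every leaf. In the leaf metric it is $3$-Lipschitz and moves points by at most $6R$. It collapses the part $\{s\le5R\}$ of each patch to a point.

For $b\in P$ put $b_n=f^nb$, and define backwards
$$
\tilde b_T=b_T,\qquad \tilde b_{n-1}=f^{-1}\pi(\tilde b_n),\qquad\Psi(b)=\tilde b_0.
$$
Call $n\in[1,T]$ \emph{active} for $b$ if $\tilde b_n$ lies in a patch. Since $f^{-1}$ contracts leaves,
\begin{equation}\label{move}
d^u(b_n,\tilde b_n)\le6R\sum_{j>n,\ j\text{ active}}\lambda^{n-j}\le\frac{6R}{\lambda-1}.
\end{equation}
So at an active time $b_n$ is within $C\sigma$ of $Z$, and hence lies in $U\cup\bar U$. By (C2), whenever $b_n\in U\cup\bar U$ there is no active time in $(n,n+m]$. In particular active times are more than $m$ apart. Moreover~(\ref{move}) and~(\ref{m}) give
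\begin{equation}\label{small}
d^u(b_n,\tilde b_n)\le\frac{24L\sigma\lambda^{-m}}{\lambda-1}<\frac\sigma{100}\qquad\text{if }n=0\text{ or }d(b_n,Z)\le2R.
\end{equation}

Take a $(10/\sigma)$-Lipschitz function $\psi_0$ with values in $[0,1]$, equal to $1$ for $|u-u_i|\le\sigma/10$ and to $0$ for $|u-u_i|\ge\sigma/5$. Let $\psi(u)$ be the value of $\psi_0$ at the horizontal coordinate of $\Psi(u,\gamma(u))$. By~(\ref{small}) with $n=0$, the function $\psi$ equals $1$ and $0$ where required.

Suppose that $d(b_n,Z)\le R$ and $d^u(b_n,b'_n)\le\sigma$. By~(\ref{small}), both $\tilde b_n$ and $\tilde b'_n$ are within leaf distance $2\sigma$ of $b_n$. So they lie in the collapsed part of the same patch. Hence $\Psi(b)=\Psi(b')$ and $\psi(u)=\psi(u')$.

Suppose that $n=T$. Join $b_T$ to $b'_T$ by a path of length at most $\sigma$ in their leaf, and apply $(f^{-1}\pi)^T$. For each point of the path there are at most $T/m+1$ active times. At the other times $\pi$ is locally the identity on the leaf. So the image path has length at most
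$$
3^{T/m+1}\lambda^{-T}\sigma\le3\sigma\lambda^{-T/2}.
$$
The Lipschitz bound on $\psi_0$ finishes the proof.
\end{proof}

\subsection{The two symmetries cannot coexist}

Put $\Omega=G_t(B^k(2\delta))\cup G_{t'}(B^k(2\delta))$. The maps $G_t$ and $G_{t'}$ are $1.1L$-bi-Lipschitz embeddings, and they differ by less than $3\varepsilon$. By invariance of domain, both $G_t^{-1}$ and $G_{t'}^{-1}$ are defined on $\Omega$, with values in $B^k(3\delta)$.

\begin{claim}
For every $v\in\Omega$,
$$
\big|\psi(\Phi_tG_t^{-1}v)-\psi(\Phi_{t'}G_{t'}^{-1}v)\big|\le C\lambda^{-T/2}.
$$
\end{claim}

\begin{proof}
We introduce the following points.
\begin{itemize}
\item $a\in P_t$ and $a'\in P_{t'}$ lie over $G_t^{-1}v$ and $G_{t'}^{-1}v$.
\item $b,b'\in P$ lie over $\Phi_tG_t^{-1}v$ and $\Phi_{t'}G_{t'}^{-1}v$.
\item $a''\in P_{t'}$ lies over $\Phi_{t'}^{-1}\Phi_tG_t^{-1}v$.
\item $\xi=g_t(a)$ and $\xi'=g_{t'}(a')$. Both lie over $v$ in the chart at $y$.
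\end{itemize}
By Claim 1, the distances
\begin{equation}\label{start}
d(\varphi_ta,b),\quad d(\varphi_{t'}a'',b),\quad d(\varphi_{t'}a',b'),\quad d(\xi,\xi')
\end{equation}
are at most $Ce^{-cN}$. Call a quantity \emph{negligible} if it is $O(D^{-A})$ for every $A$, uniformly in $v$. The distances~(\ref{start}) remain negligible under $f^j$ for $j\le T$.

Let $n$ be the first time in $[1,T]$ with $d(f^nb,Z)\le R$. If there is no such time, let $n=T$. By Claim 2 it suffices to show that $d^u(f^nb,f^nb')\le\sigma$.

\smallskip
\noindent{\bfseries Step 1. Up to time $n$.}
For $1\le j<n$ the points $f^j\varphi_ta$ and $f^j\varphi_{t'}a''$ are negligibly close to $f^jb$. By~(\ref{margin}) they miss $S$. Therefore
$$
f_t^ja=f^j\varphi_ta,\qquad f_{t'}^ja''=f^j\varphi_{t'}a'',\qquad1\le j\le n.
$$
Next, $f_t^j\xi=g_t(f_t^ja)$ is at distance more than $\sigma$ from $S$ for $0\le j<n$. For $j=0$ this holds because $\xi\in\hat U$, and for $j\ge1$ it follows from~(\ref{margin}). So $f_t^j\xi=f^j\xi$ for $j\le n$. The nearby points $f^j\xi'$, $j<n$, also miss $S$, so $f_{t'}^j\xi'=f^j\xi'$ for $j\le n$. We conclude that
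\begin{equation}\label{neg}
d(f_t^ja,f^jb),\qquad d(f_{t'}^ja'',f^jb),\qquad d(f_t^j\xi,f_{t'}^j\xi')
\end{equation}
are negligible for $1\le j\le n$.

\smallskip
\noindent{\bfseries Step 2. A little further.}
Put $s=\lceil4\log D/\log\lambda\rceil$. Then $\lambda^{-s}\le\sigma^2$, while $\Lambda^s$ is bounded by a power of $D$. The maps $f$, $f_t$ and $f_{t'}$ are $C\tau$-close, and $\tau$ is negligible. So the distances~(\ref{neg}) stay negligible for $1\le j\le n+s$, whether or not the orbits enter $S$.

By commutativity,
$$
f_t^ja=g_t^{-1}(f_t^j\xi),\qquad f_{t'}^ja'=g_{t'}^{-1}(f_{t'}^j\xi').
$$
The maps $g_t^{-1}$ and $g_{t'}^{-1}$ are $L$-Lipschitz and $2L\varepsilon$-close. Together with~(\ref{neg}) this gives
$$
d(f_{t'}^ja',f_{t'}^ja'')\le3L\varepsilon,\qquad1\le j\le n+s.
$$
The points $a'$ and $a''$ lie on the same plaque $P_{t'}$. So (U2), applied to $f_{t'}$, improves this bound to
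$$
d(f_{t'}^ja',f_{t'}^ja'')\le6L\varepsilon\lambda^{-s}\le\sigma^2,\qquad1\le j\le n.
$$

\smallskip
\noindent{\bfseries Step 3. Back to $f$.}
It follows that $d(f_{t'}^ja',f^jb)\le2\sigma^2$ for $1\le j\le n$. By~(\ref{margin}), the points $f_{t'}^ja'$ miss $S$ for $1\le j<n$. Hence $f_{t'}^ja'=f^j\varphi_{t'}a'$ for $1\le j\le n$, and this point is negligibly close to $f^jb'$. Thus $d(f^jb,f^jb')\le3\sigma^2$ for $1\le j\le n$. Now (U2), applied to $f$, gives $d^u(f^nb,f^nb')\le6\sigma^2\le\sigma$.
\end{proof}

\begin{proof}[End of the proof of Lemma 5]
The functions $\psi\circ\Phi_t$ and $\psi\circ\Phi_{t'}$ are supported in $B^k(2\delta)$. By~(\ref{transport}),
$$
\int\psi(\Phi_tu)\,\eta_t(u)\,du=\kappa_t\int_\Omega\psi(\Phi_tG_t^{-1}v)\,\hat\eta_t(v)\,dv,
$$
and the same holds with $t'$ in place of $t$. By Claims 1 and 3 the two right-hand sides are exponentially close in $N$. By Claim 1 we may replace $\eta_t$ and $\eta_{t'}$ by $\eta$ on the left. Hence
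\begin{equation}\label{upper}
\Big|\int\psi(\Phi_tu)\,\eta(u)\,du-\int\psi(\Phi_{t'}u)\,\eta(u)\,du\Big|\le C\exp(-cD^{1/2}).
\end{equation}

Since $t_i=0$, the first integral equals $\int\psi\eta\,du$, which is at least $c\sigma^k$. Since $t'_i=1$, formula~(\ref{dilate}) shows that the second integral equals
$$
e^{-k\tau}\int\psi(u)\,\eta\big(u_i+e^{-\tau}(u-u_i)\big)\,du=\big(1-k\tau+O(\tau\sigma)\big)\int\psi\eta\,du.
$$
Here we used that $\eta$ is Lipschitz and bounded away from zero. So the left-hand side of~(\ref{upper}) is at least
$$
c\,\tau\sigma^k=c\,D^{-2k}\exp(-D^{1/4}).
$$
For large $D$ this contradicts~(\ref{upper}). Lemma 5 follows, and with it Theorems 1 and 2.
\end{proof}

\subsection{Final remarks}

The argument treats each Lipschitz constant separately. It yields a residual set, and we do not claim that this set has nonempty interior.

The invariant volume in Theorem 2 enters only through the recurrence used in Lemma 2. Without it, the proof still shows that a generic $f$ commutes with no bi-Lipschitz homeomorphism, other than its powers, that permutes the unstable leaves and satisfies~(\ref{affine}).

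Uniform expansion is used both to construct the measures $\mu_{f,x}$ and to determine a symmetry along a leaf from its value at one point. The method does not settle Smale's question for diffeomorphisms that have no such subbundle.

\end{document}
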